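# Center manifolds for equations that lose derivatives, with an application to the Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a center manifold theorem for semiflows that depend smoothly on their initial data only after a loss of derivatives. The center direction may be infinite-dimensional, and no smoothing or damping is assumed. In particular, every smooth steady solution of the planar Euler equations has $C^{1,\alpha}$ local center-stable, center-unstable and center manifolds, one for each spectral gap. They are of class $C^k$ when the gap is large compared with the stretching rate of the steady flow. We also treat the Euler equations in any dimension, the inviscid limit on $\mathbb T^2$, and quasilinear wave equations.

## 1. Introduction

### 1.1. Motivation

Chen [Che] develops a theory of invariant graphs that covers well-posed and ill-posed semilinear equations. As in the classical theory [HPS], the dynamics must be Lipschitz in one complete metric, and local results are obtained by cutting off the nonlinearity. For quasilinear hyperbolic equations and ideal fluids, neither is available.

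**Loss of derivatives.** The Euler equations are well posed in $H^r$ for large $r$, but the solution map is not uniformly continuous on bounded sets [HM]. Differences of solutions are controlled only in a norm weaker than the one that guarantees existence.

**Cut-offs.** Solutions on a stable or unstable manifold decay in one time direction, so no cut-off is needed there. Solutions on a center manifold need not stay small. They must be cut off in the strong norm, and the usual radial cut-off is not even continuous in the weak norm.

**Earlier work.** Lin and Zeng [LZ13] constructed stable and unstable manifolds for the Euler equations under a gap condition. Shatah and Zeng [SZ] did so for water waves and other equations with loss of derivatives. Center manifolds in the presence of a loss are known in three situations:

- the center is finite-dimensional [Ren, dlL];
- damping restores the lost derivative [Zum];
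- the equation is semilinear and its linear part compensates for the loss [JLZ].

To my knowledge, the existence of center-stable and center manifolds for the Euler equations has remained open.

### 1.2. Informal overview of results, proofs and applications

**Invariant graphs.** The abstract result is stated precisely in Theorems 4.1 and 5.1.

**Theorem A.** *Consider a semiflow on a scale of Hilbert spaces that is smooth with a fixed loss of derivatives. Suppose that near an equilibrium its derivative expands a finite-dimensional space $E$ at rate $b$ and grows at most at rate $a<b$ on a complement. Then there is a locally invariant $C^{1,\alpha}$ manifold of codimension $\dim E$. It contains every forward orbit that stays near the equilibrium, and it repels all other nearby orbits exponentially. It is $C^k$ if $(k+1)a<b$ and the gap also holds in higher norms.*

**The Euler equations.** In the plane, no hypothesis on the steady state is needed.

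**Theorem B.** *Let $u_*$ be a smooth steady Euler flow on a smooth bounded planar domain, a periodic channel or $\mathbb T^2$. Take any $a>0$ such that the linearized operator on $H^1$ has no eigenvalue with real part $\pm a$.*

1. *In a small $H^7$ ball around $u_*$ there are locally invariant $C^{1,\alpha}$ manifolds $W^{cs}$, $W^{cu}$ and $W^c=W^{cs}\cap W^{cu}$ of finite codimension. They are tangent to the spectral subspaces for $\operatorname{Re}\lambda<a$, $\operatorname{Re}\lambda>-a$ and $|\operatorname{Re}\lambda|<a$.*
2. *They contain all solutions that stay in the ball for $t\ge0$, $t\le0$ and $t\in\mathbb R$, respectively.*
3. *Suppose the particle flow of $u_*$ has zero Lyapunov exponent and only finitely many eigenvalues lie off the imaginary axis. Then for small $a$ and every $k\geq1$, the manifolds can be taken of class $C^k$ in $H^{3k+4}$.*

Item 3 applies, for example, to the unstable Kolmogorov flow $(\sin y,0)$ on a long torus (see [LZ22] for its spectrum). Section 6 gives the result in all dimensions. It also shows that on $\mathbb T^2$ the manifolds persist for small viscosity, on a ball independent of the viscosity, and it treats quasilinear waves.

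As usual, center manifolds are only locally invariant and need not be unique. The Sobolev indices are not optimized.

**The proofs.** There are two main ingredients.

The first is a cut-off that acts separately on each dyadic frequency block. It maps a weak space into a small set of a strong space, and it is Lipschitz in every norm. It is a blid map in the sense of Belitskii and Rayskin [BR], which [Che] uses in place of bump functions. Truncation mode by mode also appears in Kostianko's work on inertial manifolds [Kos].

The second addresses a difficulty created by the first. Inserting the cut-off into the vector field destroys the energy estimates. Inserting it into the time-$T$ map gives a manifold invariant under that map only. We use instead a Lyapunov–Perron equation *with delay*, in which the center part at time $t$ is obtained by flowing the truncated state at time $t-T$. Every small true orbit satisfies this relation, and this yields invariance for all times.

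The time average in §4.2 follows Sternberg's device for passing from maps to flows. The frequency splitting in Lemma 3.2 is in the spirit of [KL]. The use of particle coordinates in §6.1 goes back to [EM] and is central in [LZ13].

### 1.3. Structure of the paper

Section 2 introduces the setting and the cut-off, and Section 3 the gap condition. Existence is proved in Section 4 and regularity in Section 5. Section 6 contains the applications.

**Guide to notation.**

- $|\cdot|_\sigma$ is the norm of $X^\sigma$, and $\|\cdot\|_\sigma$ is the operator norm on $X^\sigma$.
- $\mathbb B_\sigma(\delta)$ is the open ball of radius $\delta$ about $0$ in $X^\sigma$.
- $\|u\|_{\sigma,c}=\sup_{t\ge0}e^{-ct}|u(t)|_\sigma$.
- $C$ may change from line to line, and $C_T$ may depend on $T$.

## 2. Basic notions: scales, tame semiflows, a blid map

### 2.1. Scales and tame semiflows

Let $\Lambda\ge1$ be self-adjoint on a separable real Hilbert space $X^0$. For $i\ge0$, let $u_i$ be the spectral component of $u$ in $[2^i,2^{i+1})$. Put $\Pi_nu=\sum_{i\le n}u_i$, and define $X^\sigma$ by the norm
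$$|u|_\sigma^2=\sum_i4^{i\sigma}|u_i|_0^2 .$$
Operators interpolate: $\|\cdot\|_{\theta\sigma}\le\|\cdot\|_0^{1-\theta}\|\cdot\|_\sigma^\theta$ for $0\le\theta\le1$.

Fix integers $k,m\ge1$ and $s\ge(k+1)m$. Let $\varphi$ be a local semiflow near $0$ in $X^{s-1}$, with $\varphi_t(0)=0$ and with orbits continuous in $X^0$.

**Definition 2.1.** We call $\varphi$ *$k$-tame* if for each $T$ there is a ball about $0$ in $X^{s-1}$ on which the following holds for all $t\le T$. The map $\varphi_t$ is defined, is $C^{k+1}$ as a map into $X^0$, and satisfies
$$|D^p\varphi_t(w)[v_1,\dots,v_p]|_\sigma\le C_T\prod_{q=1}^p|v_q|_{\sigma+(p-1)m}\tag{2.1}$$
for all integers $1\le p\le k+1$ and $0\le\sigma\le s-pm$.

In particular $D\varphi_t(w)$ extends to $X^\sigma$ for every real $\sigma\in[0,s-m]$. On a convex subset of the ball, $\varphi_t$ is Lipschitz in $|\cdot|_\sigma$ with constant $\sup\|D\varphi_t\|_\sigma$. No continuity of $w\mapsto D\varphi_t(w)$ in this operator norm is assumed.

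### 2.2. The cut-off

Put $\delta_i=\delta2^{-is}$ and
$$K_\delta=\{u:\ |u_i|_0\le\delta_i\text{ for all }i\}.$$
This set is convex, and $\mathbb B_s(\delta)\subset K_\delta\subset\mathbb B_{s-1}(2\delta)$.

Choose a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[4,\infty)$. Let $L$ be the Lipschitz constant of $\varrho(z)=\chi(|z|_0^2)z$. Define
$$(Ru)_i=\delta_i\,\varrho(u_i/\delta_i),\qquad R_n=\Pi_nR,\qquad\sigma_j=s-jm .$$

**Lemma 2.2.**

1. *$R$ is the identity on $K_\delta$. Both $R$ and $R_n$ map $X^0$ into $K_{2\delta}$ and are $L$-Lipschitz in every norm $|\cdot|_\sigma$. Moreover $|Ru-R_nu|_0\le C\delta2^{-ns}$.*
2. *$R_n:X^0\to X^{s-1}$ is smooth with bounded derivatives. For a $C^j$ curve $z(\theta)$ in $X^0$, with $\partial=d/d\theta$,*
$$|\partial^j(R_nz)|_{\sigma_j}\le L|\partial^jz|_{\sigma_j}+C_\delta\sum_{p\ge2}\ \sum_{j_1+\dots+j_p=j}\ \prod_q|\partial^{j_q}z|_{\sigma_{j_q}},$$
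*where all $j_q\geq1$ and $C_\delta$ is independent of $n$.*
3. *If $0<\alpha\le1$ and $s\alpha\le\kappa$, then*
$$|R(z+v)+R(z-v)-2Rz|_0\le C_\delta|v|_\kappa^{1+\alpha}.$$

*Proof.* Item 1 is checked block by block.

The $p$th derivative of the $i$th block has norm at most $C\delta_i^{1-p}$. Since $\sigma_j+(p-1)s=\sum_q\sigma_{j_q}$, the chain rule gives item 2 in each block. We then use that the $\ell^2$ norm of a product is at most the product of the $\ell^2$ norms.

For item 3, the $i$th block is at most
$$C\min\{|v_i|_0,\ \delta_i^{-1}|v_i|_0^2\}\le C_\delta(2^{i\kappa}|v_i|_0)^{1+\alpha}.\qquad\square$$

## 3. Hyperbolicity and the gap condition

### 3.1. Definition

Let $\pi$ be a bounded finite-rank projection on $X^0$. Its range $E$ carries the norm of $X^0$. Let $A$ be a linear operator on $E$ and let $0\le a<b$. Assume
$$\|e^{-tA}\|\le C_0e^{-bt}\qquad(t\ge0).$$

**Definition 3.1.** Let $\Sigma\subset\{0,\dots,s-m\}$ contain $0$. The *gap condition holds at the levels $\Sigma$* if $E\subset X^\sigma$ for all $\sigma\in\Sigma$ and, for every $T\ge1$, as $|w|_{s-1}\to0$,

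- **(G1)** $\ \sup_{t\le T}\|\pi D\varphi_t(w)-e^{tA}\pi\|_0\to0$;
- **(G2)** $\ \limsup\|(1-\pi)D\varphi_T(w)\|_\sigma\le C_0e^{aT}$ for all $\sigma\in\Sigma$.

Here $C_0$ does not depend on $T$. This condition plays the role of the (A)(B) condition of [Che].

### 3.2. Relation to energy estimates

**Lemma 3.2.** *Suppose $E\subset X^\sigma$ for $\sigma\in\Sigma$. Let $S_t$ be linear operators with $\pi S_t=e^{tA}\pi$ and $\|(1-\pi)S_t\|_\sigma\le Ce^{at}$ for $\sigma\in\Sigma$. Assume that for each $T$ and all sufficiently small $w$:*

1. *$S_t$ and $D\varphi_t(w)$, $t\le T$, are uniformly bounded on $X^{-1}$ and on $X^{s-m+1}$;*
2. *$\sup_{t\le T}\|D\varphi_t(w)-S_t\|_{X^m\to X^0}\to0$ as $w\to0$;*
3. *$|D\varphi_T(w)v|_\sigma\le Ce^{aT}|v|_\sigma+C_T|v|_{\sigma-1}$ for $\sigma\in\Sigma$, with $C$ independent of $T$.*

*Then the gap condition holds at the levels $\Sigma$.*

*Proof.* Put $\mathcal D=D\varphi_t(w)-S_t$. For fixed $n$, assumptions 1 and 2 and interpolation give $\|\mathcal D\Pi_n\|_\sigma\to0$ for $0\le\sigma\le s-m$. Assumption 3 gives
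$$\|D\varphi_T(w)(1-\Pi_n)\|_\sigma\le Ce^{aT}+C_T2^{-n}.$$
Letting $w\to0$ and then $n\to\infty$ proves (G2).

By assumption 1,
$$\|\pi\mathcal D(1-\Pi_n)\|_0\le C_T\big(\|\pi(1-\Pi_l)\|_0+2^{l-n}\big).$$
Since $\pi$ has finite rank, $\|\pi(1-\Pi_l)\|_0\to0$. Choosing first $l$, then $n$, then $w$ proves (G1). $\square$

For a tame semiflow and $S_t=D\varphi_t(0)$, assumption 2 follows from (2.1) with $p=2$.

## 4. Existence of invariant graphs

### 4.1. Statement

**Theorem 4.1.** *Let $\varphi$ be $1$-tame and satisfy the gap condition at level $0$. Fix $a<\gamma<\beta<b$. There are constants $\delta,C>0$, a linear map $\iota:E\to X^s$ with $\pi\iota=\mathrm{id}$, and a Lipschitz map $G:X^0\to E$ with $G(0)=0$ and $DG(0)=\pi$, such that the following hold.*

1. *The set $W=\{x\in X^s:G(x)=0\}$ is a graph $\{p+\iota f(p):p\in X^s\cap\ker\pi\}$, where $f$ is Lipschitz for $|\cdot|_0$.*
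2. *Suppose $x(t)=\varphi_t(x)\in\mathbb B_s(\delta)$ for $0\le t\le t_0$. Then this orbit segment either lies in $W$ or is disjoint from $W$, and*
$$|G(x)|\le Ce^{-\beta t_0}|G(x(t_0))| .$$
3. *If the segment lies in $W$, then $|x(t)|_0\le Ce^{\gamma t}|x|_0$ for $t\le t_0$.*
4. *Every forward orbit contained in $\mathbb B_s(\delta)$ lies in $W$.*

### 4.2. A Lyapunov–Perron equation with delay

We make the construction for an arbitrary set $\Sigma$ of levels at which the gap condition holds, since Section 5 needs this.

**An unstable coordinate.** Define
$$N_0(w)=\int_0^1e^{-\tau A}\pi\varphi_\tau(w)\,d\tau-\pi w,\qquad N(w)=e^{-A}\pi\varphi_1(w)-\pi w,$$
and put $y(w)=\pi w+N_0(w)$. Along an orbit,
$$y(x(t))=e^{tA}\int_t^{t+1}e^{-\tau A}\pi x(\tau)\,d\tau .$$
Hence $\frac d{dt}y(x(t))=Ay(x(t))+N(x(t))$, and so
$$\pi x(t)=-N_0(x(t))+e^{(t-t_0)A}y(x(t_0))-\int_t^{t_0}e^{(t-\tau)A}N(x(\tau))\,d\tau .\tag{4.1}$$
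By (G1), the Lipschitz constants of $N_0$ and $N$ on $K_{2\delta}$, in the norm $|\cdot|_0$, tend to $0$ with $\delta$.

For a Borel function $u:[0,\infty)\to X^0$ set
$$Y[u](t)=-N_0(Ru(t))-\int_t^\infty e^{(t-\tau)A}N(Ru(\tau))\,d\tau .$$
This function is bounded, because $R$ has bounded range.

**Choice of constants.** The constants are chosen in the following order.

*(i)* Fix $T\ge1$ so that $M=C_0e^{aT}+2$ satisfies $2LMe^{-\gamma T}\le\frac14$.

*(ii)* Put $\iota=\Pi_n(\pi\Pi_n|_E)^{-1}$ and $Q=1-\iota\pi$. Then $Q$ is the projection onto $\ker\pi$ along $\iota E$. As $n\to\infty$, $\iota$ tends to the inclusion of $E$ in $X^\sigma$ for each $\sigma\in\Sigma$. Fix $n$ so large that $\|\iota\|_{E\to X^0}\le2$ and, by (G2),
$$\|QD\varphi_T(w)\|_\sigma\le M\qquad(\sigma\in\Sigma)$$
for all small $w$.

*(iii)* The operators $QD\varphi_T(w)$ are uniformly bounded on $X^m$. By interpolation, we can fix $\kappa\in(0,1)$ such that $\|QD\varphi_T(w)\|_\kappa\le2M$.

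*(iv)* Let $\varepsilon>0$ be small in terms of the preceding choices, with $\varepsilon\|\iota\|_{E\to X^s}\le\frac14$. Choose $\delta$ so small that all the bounds above hold on $K_{2\delta}$ and
$$L\Big(\operatorname{Lip}N_0+\frac{C_0}{b-\beta}\operatorname{Lip}N\Big)\le\varepsilon .$$
Then $Y$ is $\varepsilon$-Lipschitz for $\|\cdot\|_{0,c}$ whenever $\gamma\le c\le\beta$.

**The equation.** For $x\in X^0$ define
$$(\mathcal T_xu)(t)=\iota Y[u](t)+\begin{cases}Q\varphi_t(Rx),&0\le t<T,\\ Q\varphi_T(Ru(t-T)),&t\ge T.\end{cases}$$
Let $\sigma\in\Sigma\cup\{\kappa\}$ and $c\in[\gamma,\beta]$. The function $\mathcal T_xu$ is bounded in $X^\sigma$, and our choices give
$$\|\mathcal T_xu-\mathcal T_{x'}u'\|_{\sigma,c}\le\tfrac12\|u-u'\|_{\sigma,c}+C_1|x-x'|_\sigma .\tag{4.2}$$
The constant $C_1$ is independent of $\varepsilon$ and $\delta$.

By the contraction principle, $\mathcal T_x$ has a unique fixed point $u_x$ among Borel functions with $\|u\|_{0,\beta}<\infty$. It is bounded in each of these spaces $X^\sigma$. It vanishes for $x=0$, and
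$$\|u_x-u_{x'}\|_{\sigma,c}\le2C_1|x-x'|_\sigma .\tag{4.3}$$
Define
$$h(x)=Y[u_x](0)=\pi u_x(0),\qquad G(x)=\pi x-h(x).$$
The map $h$ is $2C_1\varepsilon$-Lipschitz on $X^0$. For $x\in K_\delta$,
$$x-u_x(0)=\iota G(x).\tag{4.4}$$

### 4.3. Proof of Theorem 4.1

For $p\in\ker\pi$, the equation $G(p+\iota e)=0$ reads $e=h(p+\iota e)$. The right side is a contraction in $e$. This proves item 1.

On $K_{2\delta}$, convergence to $0$ in $X^0$ implies convergence to $0$ in $X^{s-1}$. So by (G1), both $N_0(w)$ and $N(w)$ are $o(|w|_0)$ there. Together with (4.3) and dominated convergence, this gives $h(x)=o(|x|_0)$. Thus $DG(0)=\pi$.

Now let $x(t)\in K_\delta$ for $0\le t\le t_0$, with $t_0>0$, and put $x'=x(t_0)$. We join the true orbit to the fixed point for $x'$:
$$u(t)=x(t)\quad(t<t_0),\qquad u(t)=u_{x'}(t-t_0)\quad(t\ge t_0).$$
Set
$$g=G(x')+N_0(Rx')-N_0(Ru_{x'}(0)).$$
By (4.4), $\frac12|G(x')|\le|g|\le2|G(x')|$.

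**Sublemma 4.2.** *The function $u-\mathcal T_xu$ equals $\iota e^{(t-t_0)A}g$ for $t<t_0$ and vanishes for $t\ge t_0$.*

*Proof.* First consider the $Q$-components. For $t_0\le t<t_0+T$ we have $Qu(t)=Q\varphi_{t-t_0}(x')=Qx(t)$. Hence $Qu(t)=Qx(t)$ for all $t<t_0+T$.

On the same range, $Q(\mathcal T_xu)(t)$ is $Q\varphi_t(x)$ if $t<T$. If $t\ge T$ it is $Q\varphi_T(x(t-T))$, because $t-T<t_0$. Both expressions equal $Qx(t)$. For $t\ge t_0+T$, the two $Q$-components agree by the equation for $u_{x'}$.

Next consider the $\pi$-components. For $t\ge t_0$ they agree because $Y[u](t)=Y[u_{x'}](t-t_0)$. For $t<t_0$,
$$Y[u](t)=-N_0(x(t))-\int_t^{t_0}e^{(t-\tau)A}N(x(\tau))\,d\tau+e^{(t-t_0)A}\big(h(x')+N_0(Ru_{x'}(0))\big).$$
Subtracting this from (4.1) leaves $e^{(t-t_0)A}g$. $\square$

Since $\beta<b$, the sublemma gives $\|u-\mathcal T_xu\|_{0,\beta}\le2C_0e^{-\beta t_0}|g|$. By (4.2),
$$\|u-u_x\|_{0,\beta}\le4C_0e^{-\beta t_0}|g| .\tag{4.5}$$
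At $t=0$ the sublemma gives
$$G(x)=e^{-t_0A}g+Y[u](0)-Y[u_x](0).$$
Therefore
$$|G(x)-e^{-t_0A}g|\le4C_0\varepsilon e^{-\beta t_0}|g| .\tag{4.6}$$

This proves the inequality in item 2. If $t_0\le1$, then $|e^{-t_0A}g|\ge e^{-\|A\|}|g|$. For small $\varepsilon$, (4.6) then also gives $|G(x')|\le C|G(x)|$. So the vanishing of $G$ propagates both forward and backward along the segment, which completes item 2.

If the segment lies in $W$, then $g=0$, and (4.5) gives $u=u_x$. Item 3 now follows from (4.3).

Finally, $G$ is bounded on $\mathbb B_s(\delta)$. Letting $t_0\to\infty$ in item 2 proves item 4. $\square$

## 5. Regularity of invariant graphs

### 5.1. Statement

**Theorem 5.1.**

1. *In Theorem 4.1, $G$ is of class $C^{1,\alpha}$ on $X^\kappa$ for some $\alpha,\kappa\in(0,1)$.*
2. *Suppose that $\varphi$ is $k$-tame, that the gap condition holds at the levels $\Sigma=\{0,\sigma_1,\dots,\sigma_{k+1}\}$, and that $(k+1)\gamma\le\beta$. Then $G$ is of class $C^{k,1}$ on $X^{s-m}$.*

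*In each case $W$ is a submanifold of $X^s$ of the same class, with $T_0W=X^s\cap\ker\pi$.*

The last sentence follows from the implicit function theorem applied to $e=h(p+\iota e)$.

### 5.2. Hölder continuity of the derivative

Fix
$$0<\alpha\le\min\{\kappa/s,\ \kappa/(2m+\kappa),\ \beta/\gamma-1\}.$$

**Sublemma 5.2.** *If $w\pm v\in K_{2\delta}$ and $t\le T$, then*
$$|\varphi_t(w+v)+\varphi_t(w-v)-2\varphi_t(w)|_0\le C|v|_\kappa^{1+\alpha}.$$

*Proof.* For $|v|_\kappa\ge1$ this follows from the Lipschitz bound. Otherwise, note that $w\pm\Pi_nv\in K_{2\delta}$. By (2.1) with $p=1$ and $p=2$, the left side is at most
$$C|v-\Pi_nv|_0+C|\Pi_nv|_m^2\le C2^{-n\kappa}|v|_\kappa+C2^{2nm}|v|_\kappa^2 .$$
Choose $n$ with $2^{n(2m+\kappa)}$ comparable to $|v|_\kappa^{-1}$. $\square$

The same bound then holds for $N_0$ and $N$.

For a triple $z^+,z^-,z^0$ write $\Delta z=z^++z^--2z^0$. Let $\Psi$ be one of $Q\varphi_t$, $N_0$, $N$. We compare $z^0$ with the midpoint of $z^\pm$, and $Rz^0$ with the midpoint of $Rz^\pm$. Lemma 2.2(3) and the sublemma give
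$$|\Delta\Psi(Rz)|_0\le L\operatorname{Lip}(\Psi)\,|\Delta z|_0+C|z^+-z^-|_\kappa^{1+\alpha},$$
where the Lipschitz constant is taken on $K_{2\delta}$ in $|\cdot|_0$.

Apply this to $u^\pm=u_{x\pm v}$ and $u^0=u_x$. By (4.3),
$$|u^+(t)-u^-(t)|_\kappa^{1+\alpha}\le Ce^{\beta t}|v|_\kappa^{1+\alpha}.$$
The fixed point equation therefore yields
$$\|\Delta u\|_{0,\beta}\le\tfrac12\|\Delta u\|_{0,\beta}+C|v|_\kappa^{1+\alpha}.$$
The left side is finite, so
$$|G(x+v)+G(x-v)-2G(x)|\le C|v|_\kappa^{1+\alpha}\qquad(x,v\in X^\kappa).\tag{5.1}$$

By (5.1), the quotients $2^j(G(x+2^{-j}v)-G(x))$ converge to a limit $\ell_x(v)$, and
$$|G(x+v)-G(x)-\ell_x(v)|\le C|v|_\kappa^{1+\alpha}.$$
Again by (5.1), $\ell_x$ is additive. It is also Lipschitz, hence linear. This uniform Taylor estimate means that $G\in C^{1,\alpha}$, and item 1 is proved.

### 5.3. Higher order smoothness

Let $\mathcal T_x^{(n)}$ be $\mathcal T_x$ with $R$ replaced by $R_n$. Define $u^0_x=0$ and $u^{n+1}_x=\mathcal T^{(n)}_xu^n_x$. By Lemma 2.2(1),
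$$\|u^{n+1}_x-u_x\|_{0,\gamma}\le\tfrac12\|u^n_x-u_x\|_{0,\gamma}+C2^{-ns}.$$
So $h_n(x)=\pi u^n_x(0)$ converges to $h(x)$ uniformly in $x$.

The maps $\varphi_t\circ R_n:X^0\to X^0$ are $C^{k+1}$ with bounded derivatives. By induction and dominated convergence, so is $x\mapsto u^n_x(t)$, with bounds independent of $t$. It remains to find bounds independent of $n$.

Let $|v|_{\sigma_1}\le1$, and let $\partial$ denote differentiation along the line $x+\theta v$. We claim that
$$\|\partial^ju^n\|_{\sigma_j,\,j\gamma}\le c_j\qquad(1\le j\le k+1),\tag{5.2}$$
with $c_j$ independent of $n$, $x$ and $v$.

Assume (5.2) for all orders below $j$, and put $w=R_nu^n$. By Lemma 2.2(2),
$$\|\partial^iw\|_{\sigma_i,\,i\gamma}\le C\quad(i<j),\qquad\|\partial^jw\|_{\sigma_j,\,j\gamma}\le L\|\partial^ju^n\|_{\sigma_j,\,j\gamma}+C .$$
The derivative $\partial^j\varphi_t(w)$ is $D\varphi_t(w)\partial^jw$ plus a sum of terms
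$$D^p\varphi_t(w)[\partial^{j_1}w,\dots,\partial^{j_p}w],\qquad p\ge2,\quad j_1+\dots+j_p=j .$$
In such a term $j_q\le j-p+1$, so $\sigma_{j_q}\ge\sigma_j+(p-1)m$. Also $\sigma_j\le s-pm$. Hence (2.1) applies, and these terms are bounded in $\|\cdot\|_{\sigma_j,\,j\gamma}$.

The same argument bounds $\partial^j\varphi_t(R_nx)$, and the terms with $p\ge2$ coming from $N_0$ and $N$. The terms containing $\partial^jw$ are estimated as in (4.2), which is legitimate since $\gamma\le j\gamma\le\beta$. Thus
$$\|\partial^ju^{n+1}\|_{\sigma_j,\,j\gamma}\le\tfrac12\|\partial^ju^n\|_{\sigma_j,\,j\gamma}+C,$$
and (5.2) follows.

By polarization, the derivatives of $h_n$ of orders $1,\dots,k+1$ are uniformly bounded on $X^{s-m}$. Since $h_n$ converges uniformly, the Landau–Kolmogorov inequality shows that its derivatives up to order $k$ converge uniformly too. Hence $h\in C^{k,1}$. $\square$

**Remark 5.3 (families).** Let $\varphi^\nu$, $\nu\ge0$, be tame with uniform constants. Suppose (G1) and (G2) hold as $|w|_{s-1}+\nu\to0$. Then Lemma 3.2 and all the proofs above apply for small $\nu$, with common $T,\iota,\kappa,\delta$ and uniform bounds. Only the identity $DG^\nu(0)=\pi$ may fail for $\nu>0$. By (4.2),
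$$\sup|G^\nu-G^0|\le C\sup_{t\le T,\ w\in K_{2\delta}}|\varphi^\nu_t(w)-\varphi^0_t(w)|_0 .$$

## 6. Some applications

### 6.1. The Euler equations

Let $\mathcal M$ be a compact connected smooth domain in $\mathbb R^{d_1}\times\mathbb T^{d_2}$, possibly without boundary, with $d=d_1+d_2\ge2$. Let $\mathcal H^j$ be the space of divergence-free $H^j$ fields tangent to the boundary. The Leray projector $P$ is bounded on every $H^j$, so these spaces form an interpolation scale.

Put $\Gamma(u,v)=P(u\cdot\nabla v+v\cdot\nabla u)$. The Euler equations read
$$\partial_tU+\tfrac12\Gamma(U,U)=0 .$$
Let $u_*$ be a smooth steady solution. Write $\varphi_t$ for the flow of $w=U-u_*$ and $S_t$ for the linearized group. Let $\omega_j$ be the essential growth bound of $S_t$, $t\ge0$, on $\mathcal H^j$. Set $m=\lfloor d/2\rfloor+2$.

Fix $n\ge0$ and $a>\max\{\omega_n,0\}$, where $a$ is not the real part of an eigenvalue of the generator on $\mathcal H^n$. By [EN, Theorem V.3.1], the spectrum in $\operatorname{Re}\lambda>a$ consists of finitely many eigenvalues of finite multiplicity. The associated spectral projection $\pi$ satisfies $\|(1-\pi)S_t\|_{\mathcal H^n}\le Ce^{at}$. Let $A$ be the generator restricted to $E=\operatorname{ran}\pi$, and choose $b>a$ below the real parts of its eigenvalues.

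**Theorem 6.1.** *For every integer $r\ge n+2m$, Theorems 4.1 and 5.1(1) hold for the Euler flow, with $X^0=\mathcal H^n$ and $X^s=\mathcal H^r$. The manifold $W$ is of class $C^{k,1}$ if in addition $r\ge n+(k+1)m$, $(k+1)a<b$, and $a>\omega_j$ for $n\le j\le r$.*

We choose $\Lambda$ so that $X^\sigma=\mathcal H^{n+\sigma}$ for $0\le\sigma\le s=r-n$, with equivalent norms. The theorem follows from the next two lemmas. In this subsection $|\cdot|_{H^j}$ is the usual Sobolev norm.

We use two standard facts, for integers $l>d/2+1$ [BB, Tem].

- The Euler equations are locally well posed in $\mathcal H^l$. For each $T$ and all small $w$, $|\varphi_t(w)|_{H^l}\le C_T|w|_{H^l}$ on $[0,T]$.
- For $U\in C([0,T];\mathcal H^l)$, the equation $\partial_tv+\Gamma(U,v)=F$ is well posed in $\mathcal H^j$ for $0\le j\le l-1$, with
$$|v(t)|_{H^j}\le C\Big(|v(0)|_{H^j}+\int_0^t|F|_{H^j}\Big).\tag{6.1}$$

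The second fact is a transport estimate. Indeed, the bracket of two tangent divergence-free fields is again such a field, so
$$\Gamma(U,v)=U\cdot\nabla v+(2P-1)(v\cdot\nabla U).$$

**Lemma 6.2.** *If $s\ge(k+1)m$, the Euler flow is $k$-tame.*

*Proof.* Put $l=r-1$, $q=k+1$ and $U=u_*+\varphi_t(w)$. For small $v\in\mathcal H^l$, define $v_1,\dots,v_q$ by
$$\partial_tv_p+\Gamma(U,v_p)=-\tfrac12\sum_{0<i<p}\Gamma(v_i,v_{p-i}),\qquad v_1(0)=v,\quad v_p(0)=0\ \ (p\ge2).$$
Then $v_p$ is a $p$-homogeneous polynomial in $v$, and (6.1) gives $|v_p|_{H^{l-p}}\le C|v|_{H^l}^p$.

The field $V=U+\sum_pv_p$ solves the Euler equations up to an error $O(|v|_{H^l}^{q+1})$ in $\mathcal H^{l-q-1}$. Let $\tilde U$ be the exact solution with the same initial value. Then $\tilde U-V$ solves the equation linearized at $(\tilde U+V)/2$, with this error as source. Since $l-q>d/2+1$ and $l-q-1\ge n$, (6.1) gives
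$$|\tilde U-V|_{H^n}\le C|v|_{H^l}^{q+1},$$
uniformly in $w$. By the converse Taylor theorem [HJ, Chapter 1], $\varphi_t$ is $C^q$ from a ball of $\mathcal H^l$ into $\mathcal H^n$, and its Taylor coefficients are the $v_p$.

Finally, $\Gamma$ maps $\mathcal H^{j+m}\times\mathcal H^{j+m}$ boundedly into $\mathcal H^j$ for all $j\ge0$. So (2.1) follows by induction on $p$ from (6.1) and the polarized equations for the $v_p$. $\square$

**Lemma 6.3.** *Condition (G1) holds. Condition (G2) holds at each level $\sigma\le s-m$ for which $\omega_{n+\sigma}<a$, and $E\subset X^\sigma$ at such levels.*

*Proof.* **Step 1: the linear splitting.** Suppose $\omega_{n+\sigma}<a$, and let $\pi'$ be the corresponding spectral projection on $X^\sigma$. Its range lies in $E$.

For $v\in X^\sigma$, the orbit $S_t(1-\pi')v$ is $O(e^{at})$, so $\pi(1-\pi')v=0$. Thus $\pi=\pi'$ on $X^\sigma$. By density, $E\subset X^\sigma$, and $\|(1-\pi)S_t\|_\sigma\le Ce^{at}$.

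**Step 2: particle coordinates.** Fix $T$. Let $\Psi=\Psi^w_t$ be the particle flow of $U=u_*+\varphi_t(w)$. For $t\le T$ and small $w$, it is bounded in $H^{r-1}$. As $w\to0$ it converges to $\Psi^0_t$ uniformly, and hence in $H^{r-2}\subset C^1$.

Let $v(t)=D\varphi_t(w)v_0$, and put
$$V=\Psi^*v=(D\Psi)^{-1}v\circ\Psi,\qquad\mathsf g=D\Psi^{\mathsf T}D\Psi,\qquad\Omega=DU-DU^{\mathsf T}.$$
The linearized equation can be written as
$$\partial_tv+U\cdot\nabla v+DU^{\mathsf T}v=-\Omega v-\nabla p .$$
We compose with $\Psi$, multiply by $D\Psi^{\mathsf T}$ and apply $P$. Helmholtz's law $D\Psi^{\mathsf T}(\Omega\circ\Psi)D\Psi=\Omega|_{t=0}$ then gives
$$\frac d{dt}P(\mathsf gV)=-P(\Omega|_{t=0}V).\tag{6.2}$$

On $\mathcal H^0$, the operator $P\mathsf g$ is uniformly positive definite. So (6.2) is a linear ordinary differential equation for $P(\mathsf gV)$ with bounded coefficient. This coefficient converges in operator norm as $w\to0$, because $\mathsf g$ and $\Omega|_{t=0}$ converge uniformly.

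It follows that $\mathcal V_t(w):v_0\mapsto V(t)$ converges to $\mathcal V_t(0)$ in operator norm on $\mathcal H^0$. By (6.1), it is uniformly bounded on $\mathcal H^{r-2}$. By interpolation, it converges in norm on $\mathcal H^j$ for all $j\le r-3$.

Put $\Theta=\Psi^w_t\circ(\Psi^0_t)^{-1}$, and let $\Theta_*$ denote push-forward. Since $m\ge3$, we have shown that
$$D\varphi_t(w)=\Theta_*(S_t+\mathcal E),\qquad\sup_{t\le T}\|\mathcal E\|_\sigma\to0\quad(0\le\sigma\le s-m).\tag{6.3}$$

**Step 3: conclusion.** The diffeomorphism $\Theta$ tends to the identity in $H^{r-2}$. So on these spaces $\Theta_*\to1$ strongly, and $\limsup\|\Theta_*\|_\sigma$ is bounded independently of $T$.

The $L^2$ adjoint of $\Theta_*$ is $z\mapsto P(D\Theta^{\mathsf T}z\circ\Theta)$, which also tends strongly to $1$. The $L^2$-continuous functionals are dense in the dual of $\mathcal H^n$, and $\pi$ has finite rank. Hence $\|\pi(\Theta_*-1)\|_0\to0$. With (6.3), this proves (G1).

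For (G2), write
$$(1-\pi)D\varphi_T(w)=(1-\pi)\Theta_*(1-\pi)S_T+(1-\pi)(\Theta_*-1)\pi S_T+(1-\pi)\Theta_*\mathcal E .$$
The first term has norm at most $Ce^{aT}$ by Step 1. The second tends to $0$ because $E$ is finite-dimensional. The third tends to $0$ by (6.3). $\square$

**The planar case.** Let $d=2$, and let
$$\mu=\lim_{t\to\infty}t^{-1}\log\|D\Psi^0_t\|_{L^\infty}$$
be the Lyapunov exponent of the particle flow. It vanishes for shear flows and circular flows. By area preservation, it is unchanged by time reversal.

*Proof of Theorem B.* The vorticity $\xi$ of $S_tv$ satisfies
$$\partial_t\xi+u_*\cdot\nabla\xi=-S_tv\cdot\nabla\operatorname{curl}u_* .$$
We integrate along the particle flow and use $|v|_{H^j}\le C(|\operatorname{curl}v|_{H^{j-1}}+|v|_{L^2})$. For $j\ge1$ this gives
$$|S_tv|_{H^j}\le C\|D\Psi^0_t\|_{L^\infty}^{j-1}|v|_{H^j}+C_t|v|_{H^{j-1}} .\tag{6.4}$$
Since $H^j$ embeds compactly in $H^{j-1}$, we obtain the known bound $\omega_j\le(j-1)\mu$ (compare [SL]).

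In particular $\omega_1\le0$ for every steady state. Theorem 6.1 with $n=1$ and $m=3$ gives $W^{cs}$, in $H^7$ for item 1 and in $H^{3k+4}$ for item 3. Reversing time gives $W^{cu}$.

The derivatives at $0$ of the two defining maps are spectral projections for disjoint parts of the spectrum. So the two manifolds are transverse in a smaller ball. Their intersection $W^c$ inherits the stated properties. $\square$

The same argument gives a center manifold in any dimension, whenever Theorem 6.1 applies in both time directions.

The next corollary shows that $W^{cs}$ governs the time needed to leave a neighborhood of $u_*$.

**Corollary 6.4.** *Let $d=2$, $n=1$ and $a>(r-1)\mu$. Let $\tau(w)$ be the exit time from a sufficiently small $H^r$ ball. Then*
$$\tau(w)\ge\gamma^{-1}\log\frac1{|w|_{H^r}}-C\quad\text{on }W,\qquad\tau(w)\le\beta^{-1}\log\frac1{|G(w)|}+C\quad\text{off }W.$$

*Proof.* The second bound follows from Theorem 4.1(2).

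For the first, the vorticity $\xi$ of $w(t)$ satisfies $\partial_t\xi+U\cdot\nabla\xi=-w\cdot\nabla\operatorname{curl}u_*$. Hence, for fixed $t$ and $w$ small in $H^r$, (6.4) holds with $j=r$ and with $\varphi_t(w)$ in place of $S_tv$. Choose $t_1$ large and interpolate $H^{r-1}$ between $H^r$ and $H^1$. This gives
$$|\varphi_{t_1}(w)|_{H^r}\le\tfrac12e^{\gamma t_1}|w|_{H^r}+C|w|_{H^1}.$$
Iterating and using Theorem 4.1(3), we get $|w(t)|_{H^r}\le Ce^{\gamma t}|w|_{H^r}$ up to the exit time. $\square$

### 6.2. The inviscid limit

On $\mathbb T^2$, let $\varphi^\nu$ be the Navier–Stokes semiflow with viscosity $\nu$ and force $-\nu\Delta u_*$, centered at the steady state $u_*$. Let $a$ and $\pi$ be as in §6.1, with $n=1$.

**Theorem 6.5.** *There are $\nu_0,\delta>0$ such that, for $0\le\nu\le\nu_0$, the semiflow $\varphi^\nu$ has a $C^{1,\alpha}$ manifold $W^\nu$ with properties 1–4 of Theorem 4.1 in the $H^7$ ball of radius $\delta$. All constants are independent of $\nu$. As $\nu\to0$, the graphs $W^\nu$ converge to $W^0$ at rate $O(\nu)$ in $C^0$, and also converge in $C^1$.*

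*Proof.* Take $X^\sigma=\mathcal H^{\sigma+1}$, $m=3$ and $s=6$. On the torus, viscosity only improves the energy estimates. So Lemma 6.2 and assumption 1 of Lemma 3.2 hold uniformly in $\nu$.

Subtracting the viscous and inviscid equations, we obtain for $t\le T$
$$|\varphi_t^\nu(w)-\varphi^0_t(w)|_0\le C_T\nu,\qquad|(D\varphi_t^\nu(w)-S_t)v|_0\le C_T(\nu+|w|_{s-1})|v|_m .$$
The $L^2$ estimate for the linearized vorticity gives
$$|D\varphi^\nu_T(w)v|_{H^1}\le C|v|_{H^1}+C_T|v|_{L^2}.$$
Thus Lemma 3.2 and Remark 5.3 apply. Convergence in $C^1$ follows from convergence in $C^0$ and the uniform $C^{1,\alpha}$ bound. $\square$

### 6.3. Quasilinear wave equations

Let $\mathcal L(x,u,p)$ be smooth, and consider on $\mathbb T^d$ the equation
$$\partial_t^2u=\operatorname{div}\mathcal L_p(x,u,\nabla u)-\mathcal L_u(x,u,\nabla u).$$
Let $u_*$ be a smooth stationary solution along which $\mathcal L_{pp}$ is positive definite.

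**Theorem 6.6.** *For every $k$ and all sufficiently large $r$, the point $(u_*,0)$ has $C^k$ local center-stable, center-unstable and center manifolds in $H^{r+1}\times H^r$. The first two have codimension equal to the Morse index of $u_*$.*

*Proof.* Take $X^\sigma=H^{\sigma+3}\times H^{\sigma+2}$, an even $m>d/2+2$, and $s=(k+1)m$.

The linearized equation is $\partial_t^2v+H(t)v=0$, where $H(t)$ is a symmetric elliptic operator. The standard theory [HKM] gives well-posedness of the nonlinear equation in $X^{s-1}$, and of the linearized equation in $X^\sigma$ for $-1\le\sigma\le s-2$. The higher Taylor coefficients solve the linearized equation. Their sources are products of lower coefficients and their gradients, differentiated at most once. Tameness therefore follows as in Lemma 6.2.

At $u_*$, the operator $H_*$ has finitely many negative eigenvalues $-\lambda_j^2$, with $\lambda_j>0$ and smooth eigenfunctions $e_j$. Let $\pi$ be the spectral projection onto the span of the vectors $(e_j,\lambda_je_j)$. Then $(1-\pi)S_t$ grows at most linearly on every $X^\sigma$. So we may take $b=\min\lambda_j$ and $a>0$ arbitrarily small. If there are no negative eigenvalues, there is nothing to prove.

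It remains to check assumption 3 of Lemma 3.2 for even $\sigma\le s-m$. Choose $c$ with $H_*+c\ge1$. Let $J=(H_*+c)^{(\sigma+2)/2}$, which is a differential operator, and put $z=Jv$. Then
$$\partial_t^2z+H(t)z=[H(t)-H_*,J]v .$$
For $t\le T$, the right side has $L^2$ norm at most $C_T|w|_{s-1}|v|_{H^{\sigma+3}}$.

Consider the energy
$$\mathfrak e=|\partial_tz|_{L^2}^2+\langle(H(t)+c)z,z\rangle .$$
For small $w$ it is equivalent to $|(v,\partial_tv)|_\sigma^2$, with constants independent of $T$. It satisfies
$$\mathfrak e'\le C_T|w|_{s-1}\,\mathfrak e+C|z|_{L^2}\,\mathfrak e^{1/2}.$$
Moreover $|z(t)|_{L^2}\le C_T|(v,\partial_tv)(0)|_{\sigma-1}$. For small $w$, Gronwall's inequality gives
$$\mathfrak e(T)^{1/2}\le2\,\mathfrak e(0)^{1/2}+C_T|(v,\partial_tv)(0)|_{\sigma-1},$$
which is assumption 3.

Theorems 4.1 and 5.1(2) now give the center-stable manifold in $X^s$, and by restriction in all smoother spaces. Time reversal and transversality give the other two manifolds. $\square$

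## References

[BB] J.-P. Bourguignon, H. Brezis, Remarks on the Euler equation, *J. Funct. Anal.* 15 (1974).

[BR] G. Belitskii, V. Rayskin, A new method of extension of local maps of Banach spaces. Applications and examples, *Contemp. Math.* 733 (2019).

[Che] D. Chen, Existence and regularity of invariant graphs for cocycles in bundles: partial hyperbolicity case, arXiv:1903.07483.

[dlL] R. de la Llave, A smooth center manifold theorem which applies to some ill-posed partial differential equations with unbounded nonlinearities, *J. Dynam. Differential Equations* 21 (2009).

[EM] D. Ebin, J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, *Ann. of Math.* 92 (1970).

[EN] K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

[HJ] P. Hájek, M. Johanis, *Smooth Analysis in Banach Spaces*, De Gruyter, 2014.

[HKM] T. Hughes, T. Kato, J. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, *Arch. Ration. Mech. Anal.* 63 (1977).

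[HM] A. Himonas, G. Misiołek, Non-uniform dependence on initial data of solutions to the Euler equations of hydrodynamics, *Comm. Math. Phys.* 296 (2010).

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[JLZ] J. Jin, Z. Lin, C. Zeng, Dynamics near the solitary waves of the supercritical gKdV equations, *J. Differential Equations* 267 (2019).

[KL] G. Keller, C. Liverani, Stability of the spectrum for transfer operators, *Ann. Scuola Norm. Sup. Pisa* 28 (1999).

[Kos] A. Kostianko, Inertial manifolds for the 3D modified-Leray-α model with periodic boundary conditions, *J. Dynam. Differential Equations* 30 (2018).

[LZ13] Z. Lin, C. Zeng, Unstable manifolds of Euler equations, *Comm. Pure Appl. Math.* 66 (2013).

[LZ22] Z. Lin, C. Zeng, Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs, *Mem. Amer. Math. Soc.* 275 (2022).

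[Ren] M. Renardy, A centre manifold theorem for hyperbolic PDEs, *Proc. Roy. Soc. Edinburgh Sect. A* 122 (1992).

[SL] R. Shvydkoy, Y. Latushkin, The essential spectrum of the linearized 2D Euler operator is a vertical band, *Contemp. Math.* 327 (2003).

[SZ] J. Shatah, C. Zeng, Stable and unstable manifolds for capillary gravity water waves and a class of nonlinear PDEs, preprint.

[Tem] R. Temam, On the Euler equations of incompressible perfect fluids, *J. Funct. Anal.* 20 (1975).

[Zum] K. Zumbrun, Conditional stability of unstable viscous shock waves in compressible gas dynamics and MHD, *Arch. Ration. Mech. Anal.* 198 (2010).
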